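\documentclass[11pt,a4paper]{article}
\usepackage[vmargin=24mm,hmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\St}{\mathbb S}
\newcommand{\dd}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bg}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ls}{\lesssim}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]

\begin{document}

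\centerline{\Large\bf Global stability of planar shock and rarefaction waves}
\smallskip
\centerline{\Large\bf for the 2D compressible Navier--Stokes equations}
\smallskip
\centerline{\Large\bf with density-dependent bulk viscosity}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract:}~~We study the two-dimensional barotropic Navier--Stokes
equations on $\R\times\T$ with pressure $\rho^\gamma$, constant shear
viscosity and bulk viscosity $b\rho^\beta$, where $1\le\beta<\gamma$. We prove
that weak planar viscous shocks are globally asymptotically stable. Every
Sobolev perturbation with positive density, however large, generates a unique
global strong solution, and this solution converges uniformly to the shifted
shock profile. The admissible shock strength does not depend on the
perturbation. Planar rarefaction waves of any strength are globally stable as
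well. The main new step is a contraction estimate for a weighted relative energy
with a pressure corrector, which requires no bound on the density. It provides
the finite total dissipation from which a time-uniform density bound is then
derived.

\vskip 1mm
{\bf AMS Subject Classification 2020:}\quad 35Q35; 35B35; 35L67; 76N10.

\section{Introduction and main results}

Let $\Omega=\R\times\T$ with $\T=\R/\mathbb Z$. The density $\rho>0$ and the
velocity $u=(u_1,u_2)$ of a viscous barotropic gas in $\Omega$ obey
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\Div(\rho u)=0,\\[1mm]
(\rho u)_t+\Div(\rho u\otimes u)+\nabla P(\rho)
=\mu\Delta u+\nabla\bigl((\mu+\lambda(\rho))\Div u\bigr).
\end{cases}
\end{equation}
We adopt the Vaigant--Kazhikhov constitutive laws
\begin{equation}\label{laws}
P(\rho)=\rho^\gamma,\qquad \lambda(\rho)=b\rho^\beta,\qquad
\mu,b>0,\qquad 1\le\beta<\gamma .
\end{equation}
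In particular, the linear law is admitted for every $\gamma>1$. Any other period
in $x_2$ reduces to this one by a scaling that only changes $\mu$ and $b$. The
initial data connect two different states:
\begin{equation}\label{data}
(\rho,u)|_{t=0}=(\rho_0,u_0)\to(\rho_\pm,u_\pm e_1)
\quad\text{as }x_1\to\pm\infty,\qquad \rho_\pm>0 .
\end{equation}
The solution is expected to approach the viscous counterpart of the Riemann
solution with these end states. We ask whether this happens for \emph{all}
initial data when the Riemann solution is a single shock or a single
rarefaction wave.

In one dimension, Matsumura and Nishihara proved the stability of viscous shocks
\cite{MN85} and rarefaction waves \cite{MN86} under small perturbations, and
later treated large perturbations of rarefaction waves \cite{MN92}. Kang and
Vasseur \cite{KV} discovered that, for a class of degenerate viscosities, a
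weighted relative entropy around a weak shock decreases up to a shift, whatever
the size of the perturbation. Their method of $a$-contraction led to the
stability of composite waves \cite{KVW,KVW2}. Very recently, Zhang and Zhao
\cite{ZZ} obtained the asymptotic stability of one-dimensional viscous shocks
under large perturbations.

In several dimensions, the asymptotic stability theory concerns small
perturbations. We refer to Zumbrun \cite{Z} for the spectral approach, to Wang
and Wang \cite{WW} for weak planar shocks with periodic transverse variables,
and to Li and Wang \cite{LW} for planar rarefaction waves. For large
two-dimensional data, Chen, Cheng, Vasseur and Wang \cite{CCVW} construct weak
solutions for a different density-dependent viscosity and prove the stability of
planar Euler shocks in the vanishing viscosity limit. We know of no earlier
result on the uniform convergence, as $t\to\infty$, of arbitrarily large
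multidimensional Navier--Stokes flows to a viscous shock.

Such a result contains a global regularity theorem for large data, and this is
the reason for choosing \eqref{laws}. Global strong solutions were obtained by
Vaigant and Kazhikhov \cite{VK} for $\beta>3$, by Huang and Li \cite{HL} for
$\beta>4/3$, and by Fan, Jiang, Li and L\"u \cite{FJLL} for $\beta>1$. The case
$\beta=1$ was settled by Li, Liang and Ye \cite{LLY} in the plane with far-field
vacuum, and by Fan, Huang and Lei \cite{FHL} on the torus. In those settings the
energy is finite and decreasing. A shock, by contrast, dissipates energy at a
constant rate for all time, and the energy relative to it is not monotone.

\medskip
We fix a smooth pair $(\hat\rho,\hat u)(x_1)$ with $\hat\rho>0$ that equals
$(\rho_\pm,u_\pm e_1)$ for $\pm x_1\ge1$. Function spaces and integrals
$\int\cdot\dd$ are taken over $\Omega$, and $\|f\|_p=\|f\|_{L^p(\Omega)}$. The
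data are only required to satisfy
\begin{equation}\label{reg0}
\inf\rho_0>0,\qquad \rho_0-\hat\rho\in H^1\cap W^{1,4},\qquad u_0-\hat u\in H^2 .
\end{equation}

\begin{definition}[Strong solution]
A solution of \eqref{NS}--\eqref{data} on $[0,T^*)$ is \emph{strong} if, for
each $T<T^*$, the density has a positive lower bound on $\Omega\times[0,T]$ and
\begin{gather*}
\rho-\hat\rho\in C([0,T];H^1\cap W^{1,4}),\qquad
u-\hat u\in C([0,T];H^2)\cap L^2(0,T;W^{2,4}),\\
u_t\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1).
\end{gather*}
\end{definition}

After a reflection and a Galilean transformation, any Lax shock is stationary
and satisfies
\begin{equation}\label{RH}
\rho_-u_-=\rho_+u_+=m>0,\qquad mu_-+P(\rho_-)=mu_++P(\rho_+),\qquad
\delta\triangleq u_--u_+>0 .
\end{equation}
Its viscous profile $(\rho^s,u^se_1)(x_1)$ is the heteroclinic solution of
\begin{equation}\label{profile}
\rho^su^s=m,\qquad
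(2\mu+\lambda(\rho^s))(u^s)'=m(u^s-u_-)+P(\rho^s)-P(\rho_-),
\end{equation}
normalized by $u^s(0)=(u_-+u_+)/2$.

\begin{theorem}[Global stability of planar shocks]\label{T1}
Assume \eqref{laws} and let $\rho_->0$. There is $\delta_0>0$, depending only on
$\mu,b,\beta,\gamma,\rho_-$, with the following property. If \eqref{RH} holds
with $\delta\le\delta_0$, then for all data satisfying \eqref{reg0} the problem
\eqref{NS}--\eqref{data} has a unique global strong solution. Its density lies
between two positive constants on $\Omega\times[0,\infty)$. Moreover, there is a
shift $X\in C^1([0,\infty))$ with $X(0)=0$ such that
\[
\lim_{t\to\infty}\ \sup_{x\in\Omega}
\bigl|(\rho,u)(x,t)-(\rho^s,u^se_1)(x_1-X(t))\bigr|=0,
\qquad \lim_{t\to\infty}\dot X(t)=0 .
\]
The energy $E$ relative to the shifted profile, defined in \eqref{ED}, satisfies
$E(t)\le4E(0)$ for all $t\ge0$.
\end{theorem}

\begin{theorem}[Global stability of planar rarefaction waves]\label{T2}
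Assume \eqref{laws}, and let $(\rho_\pm,u_\pm)$ be connected by a rarefaction
wave $(\rho^r,u^r)(x_1/t)$ of the isentropic Euler equations, of any strength.
For all data satisfying \eqref{reg0} there is a unique global strong solution.
Its density lies between two positive constants, and
\[
\lim_{t\to\infty}\ \sup_{x\in\Omega}
\bigl|(\rho,u)(x,t)-(\rho^r,u^re_1)(x_1/t)\bigr|=0 .
\]
\end{theorem}

We make no claim about strong shocks, about $\beta\ge\gamma$, or about a limit
of $X(t)$. Note that the perturbations need not be integrable.

\bigskip
\textbf{Methodology.}
There is a circularity to be broken. Density bounds require a bound on the total
dissipation, while the relative energy estimate near a shock seems to require a
density bound. A bootstrap between the two would make $\delta_0$ depend on the
data. We therefore prove the energy estimate first, without any pointwise
information.

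The weight, the shift and a nonlinear Poincar\'e inequality are taken from Kang
and Vasseur \cite{KV}. Their effective velocity is not available here, so the
Poincar\'e inequality is applied to the velocity, as in the small-data analysis
of \cite{KVW2}. Two difficulties then arise. First, the weight produces the flux
of the relative energy, which contains $\rho^\gamma$ times the velocity
perturbation. This term is not controlled by the energy and the dissipation. We
add a corrector of size $\delta^3$, built from an inverse of the divergence
adapted to the shock layer. It is a weighted form of Lions' pressure test
\cite{Lions}, and it yields the missing integrability of the pressure. Second,
the Poincar\'e inequality must be used with its precise constant, although the
bulk viscosity is lost where the density is small. We show that this loss
affects only a negligible part of the velocity.

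For the density bound we use the scheme of Li, Liang and Ye \cite{LLY}: moments
that grow more slowly than any power of the maximal density, a logarithmic
energy estimate with a fixed normalization, and a cost of order $1/j$ for the
$j$-th doubling of the density. Since the shock itself dissipates forever, we
run this argument on time windows whose length is a negative power of the
density level. The contribution of the shock is then summable over the levels.
Finally, the density converges uniformly because the perturbation of the
effective viscous flux tends to zero in the mean along particle paths.

Section~\ref{S2} collects notation and known inequalities. The contraction
estimate is proved in Section~\ref{S3}. Sections~\ref{S4} and~\ref{S5} bound the
density near a general planar wave, and Section~\ref{S6} proves both theorems.
The estimates for the inverse divergence are given in Appendix~\ref{SA}.

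\section{Preliminaries}\label{S2}

We write $f\ls g$ for $f\le Cg$, and we set
\begin{gather*}
\bar f=\int_\T f\,\mathrm dx_2,\qquad \Omega_n=[n,n+1]\times\T,\qquad
\nabla^\perp=(\partial_2,-\partial_1),\qquad D_t=\partial_t+u\cdot\nabla,
\qquad \dot u=D_tu,\\
d=\Div u,\qquad \omega=\curl u=\nabla^\perp\cdot u,\qquad
h=2\mu+\lambda,\qquad \theta(\rho)=2\mu\log\rho+\tfrac b\beta\rho^\beta .
\end{gather*}
When no argument is shown, $P,\lambda,h,\theta$ are evaluated at $\rho$. The
mass equation reads $D_t\theta=-hd$.

The following local result is classical. It is obtained by linearization and
contraction in $L^2$; see \cite{Sol,CCK}, and \cite{LL} for density-dependent
bulk viscosity. The background $(\hat\rho,\hat u)$ only adds smooth terms of
lower order.

\begin{lemma}[Local existence]\label{Lloc}
Under \eqref{reg0} there is a unique strong solution on an interval $[0,T_0]$,
where $T_0>0$ depends on the data only through a lower bound for $\rho_0$ and an
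upper bound for the norms in \eqref{reg0}.
\end{lemma}

We compare the solution with a planar wave $(r,Ue_1)(x_1,t)$, where $r$ takes
values in a compact subset of $(0,\infty)$. This wave will be the shifted shock
profile or a smooth rarefaction wave. Put
\[
\varphi=\rho-r,\quad w=u-Ue_1,\quad
\Pi=\frac{P-P(r)-P'(r)\varphi}{\gamma-1},\quad \eta=\frac12\rho|w|^2+\Pi,\quad
\fq=\rho w_1^2+(\gamma-1)\Pi,
\]
and
\begin{equation}\label{ED}
E=\int\eta\dd,\qquad
D=\int\bigl(\mu|\nabla w|^2+(\mu+\lambda)(\Div w)^2\bigr)\dd
=\int\bigl(\mu\omega^2+h(\Div w)^2\bigr)\dd .
\end{equation}
The viscous force in \eqref{NS} equals $\Div\St+\partial_1(h(r)\partial_1U)e_1$,
where
\[
\St=\mu\nabla w+\bigl[(\mu+\lambda)\Div w+(\lambda-\lambda(r))\partial_1U\bigr]\mathrm{Id}.
\]
From the mass equation we have
\begin{equation}\label{Pi}
\Pi_t+\Div(\Pi u)=-(P-P(r))\,d-\frac\varphi r\,D_tP(r).
\end{equation}
Since $\Pi\asymp\varphi^2(1+\rho)^{\gamma-2}$ and $1\le\beta<\gamma$, the
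following pointwise bounds hold:
\begin{equation}\label{pw}
\begin{gathered}
P\ls1+\eta,\qquad \rho\ls h\ls1+\eta^{\beta/\gamma},\qquad
\min\{|w|^2,1\}\ls\eta,\\
|\varphi|+\rho|w|+|P-P(r)|\ls\sqrt\eta+\eta,\qquad
\varphi^2+|\lambda-\lambda(r)|^2\ls h\eta .
\end{gathered}
\end{equation}

Next we list the Gagliardo--Nirenberg, Jacobian \cite{CLMS},
Beale--Kato--Majda \cite{BKM} and div--curl inequalities on $\Omega$. The first
three follow from their planar versions by localization. The last one is an
identity for $\bar v$, and it follows from \eqref{green} for $v-\bar v$.

\begin{lemma}\label{Lineq}
For $2\le q<\infty$, and with $C$ independent of $q$,
\begin{gather*}
\|f\|_q\le C\sqrt q\,\|f\|_2^{2/q}\|f\|_{H^1}^{1-2/q},\qquad
\Bigl|\int f\det\nabla v\dd\Bigr|\le C\|f\|_{H^1}\|\nabla v\|_2^2,\\
\|\nabla v\|_\infty\le C\bigl(1+\|\nabla v\|_4+\|\Div v\|_\infty+\|\curl v\|_\infty\bigr)
\log\bigl(e+\|\nabla v\|_{W^{1,4}}\bigr),\\
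\|\nabla v\|_q\le C_q\bigl(\|\Div v\|_q+\|\curl v\|_q\bigr).
\end{gather*}
\end{lemma}

For $v\in H^1$ and $2\le q<\infty$ we also have
\begin{equation}\label{modes}
\|v-\bar v\|_q\le C_q\|\nabla v\|_2,\qquad
\|\bar v\|_\infty^2\le2\|v\|_2\|\nabla v\|_2 .
\end{equation}
The set $\{\rho\le r/2\}$ has measure at most $CE$. By \eqref{modes}, the
integral of $|v|^2$ over it is at most
$C\|\nabla v\|_2^2+CE\|v\|_2\|\nabla v\|_2$. Therefore
\begin{equation}\label{poinc}
\|v\|_{H^1}\le C_M\bigl(\|\sqrt\rho\,v\|_2+\|\nabla v\|_2\bigr)
\qquad\text{whenever }E\le M .
\end{equation}

Finally, we quote the nonlinear Poincar\'e inequality of Kang and Vasseur.

\begin{lemma}[{\cite[Proposition 3.3]{KV}}]\label{LKV}
For each $C_*>0$ there is $\kappa_0\in(0,1)$ with the following property. If
$\sqrt{y(1-y)}\,W'\in L^2(0,1)$ and $\int_0^1W^2\dy\le C_*$, then
\[
(1+\kappa_0)\int_0^1W^2\dy+\frac23\int_0^1W^3\dy
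\le\frac1{\kappa_0}\Bigl(\int_0^1(W^2+2W)\dy\Bigr)^2
+(1-\kappa_0)\int_0^1y(1-y)|W'|^2\dy .
\]
\end{lemma}

\section{Contraction of the relative energy}\label{S3}

In this section $(\rho,u)$ is a strong solution on $[0,T^*)$, $X$ is a $C^1$
function, and $(r,U)=(\rho^s,u^s)(x_1-X(t))$. A prime on $r$, $U$ or $y$ denotes
$\partial_1$. We always take $\delta$ small. Unless marked by a subscript,
constants depend only on $\mu,b,\beta,\gamma,\rho_-$, and $o(1)$ denotes a
quantity that tends to zero with $\delta$ at a rate depending only on these
parameters. Define
\[
c_*=\sqrt{P'(\rho_-)},\quad \alpha=\frac{\gamma+1}2\rho_-,\quad h_-=h(\rho_-),\quad
\nu=\sqrt\delta,\quad y=\frac{u_--U}\delta,\quad a=1-\nu y .
\]
By \eqref{RH}, $r=\rho_-+O(\delta)$ and $U=c_*+O(\delta)$. The right-hand side
of \eqref{profile}, as a function of $u^s$, vanishes at $u_\pm$ and has second
derivative $2\alpha+O(\delta)$. Hence
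\begin{equation}\label{yprime}
U'=-\delta y',\qquad h_-y'=\alpha\delta\,(1+O(\delta))\,y(1-y),\qquad
|y''|\ls\delta y' .
\end{equation}
The probability measure $y'\dd$ is Lebesgue measure in the variables
$(y,x_2)\in(0,1)\times\T$. We put
\[
\av f=\int fy'\dd,\qquad |f|_q=\av{|f|^q}^{1/q},\qquad s=\av\eta^{1/2},\qquad
N=s^2+D/\delta+|\av w|^2 .
\]
Note that $s^2\ls\delta E$. The goal of the section is the following estimate.

\begin{proposition}\label{Pcon}
There are $\delta_0,c>0$, depending only on $\mu,b,\beta,\gamma,\rho_-$, such
that for $\delta\le\delta_0$ one can choose $X\in C^1([0,T^*))$ with $X(0)=0$
and
\begin{equation}\label{con}
E(t)+c\int_0^t(D+\delta s^2)\dt\le4E(0),\qquad
|\dot X|\le C_{\delta,E(0)}(1+D)s .
\end{equation}
\end{proposition}

We begin with weighted Sobolev inequalities.

\begin{lemma}\label{Lsob}
Let $2\le q<\infty$. If $f=f(x_1)$, then
\begin{equation}\label{ker}
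|f-\av f|_q\le\int_\R\bigl(y(1-y)\bigr)^{1/q}|\partial_1f|\,\mathrm dx_1 .
\end{equation}
Moreover, $|w-\bar w|_q\le C_q\sqrt{\delta N}$ and $|w|_q\le C_q\sqrt N$. If $s$
is smaller than a fixed constant, then $N\ls s^2+D/\delta$.
\end{lemma}

\begin{proof}
Viewing $f$ as a function of $y$, we have
$f(y)-\av f=\int_0^1(\xi-\one_{\xi>y})f_y(\xi)\,\mathrm d\xi$. The kernel has
$L^q(\mathrm dy)$ norm at most $(\xi(1-\xi))^{1/q}$, which gives \eqref{ker}.
Since $(y(1-y))^{2/q-1}$ is integrable on $(0,1)$, the Cauchy--Schwarz
inequality and \eqref{yprime} give $|\bar w-\av w|_q\le C_q\sqrt{D/\delta}$. By
\eqref{modes}, $|w-\bar w|_q\le C_q\sqrt D$. Finally, if $s$ is small, then
$\av{\one_{\rho\ge r/2}}\ge1/2$, so that $|\av w|\ls s+|w-\av w|_2$.
\end{proof}

Let $\Delta^{-1}$ denote the inverse Laplacian on functions with zero mean in
$x_2$. We define a vector field $\Bg f$ by
\begin{equation}\label{Bdef}
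y'\Bg f=e_1\int_{-\infty}^{x_1}y'\bigl(\bar f-\av f\bigr)
+\nabla\Delta^{-1}\bigl(y'(f-\bar f)\bigr),
\quad\text{so that}\quad \Div(y'\Bg f)=y'(f-\av f).
\end{equation}
The next lemma is proved in Appendix~\ref{SA}.

\begin{lemma}\label{LB}
For $2\le q<\infty$, scalar functions $f,\tilde f$ and vector fields $v$,
\[
|\Bg f|_q+|\nabla\Bg f|_q\le\frac{C_q}\delta|f|_q,\qquad
|\Bg\Div v|_q\le\frac{C_q}\delta|v|_q .
\]
If $q>2$, then also
$|\Bg(f\tilde f)|_q\le C_q\delta^{-1}|f|_q\|\tilde f\|_2$.
\end{lemma}

Set $\kappa=(\gamma-\beta)/4$ and $q_0=2\gamma/(\gamma-\beta)$. Fix a smooth
function $g\ge0$ with $g(\rho)=0$ for $\rho\le2\rho_-$ and $g(\rho)=\rho^\kappa$
for $\rho\ge3\rho_-$. The corrected energy and the energy flux are
\[
\mathcal E=\int a\eta\dd-\delta^3\mathcal J,\qquad
\mathcal J=\av{\rho w\cdot\Bg g},\qquad F=u_1\eta+(P-P(r))w_1 .
\]
Below, $C(s)$ denotes nondecreasing functions of $s$ that do not depend on
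$\delta$ or on the solution.

\begin{lemma}\label{Levol}
We have $E/2\le\mathcal E\le2E$ and
\begin{equation}\label{evol}
\mathcal E'\le\dot XY-\nu\av F+\delta\av\fq-D-c\delta^3\av{Pg}+C(s)\nu\delta N .
\end{equation}
Here $Y$ is a continuous function of $t$ and $X$ of the form
\begin{equation}\label{Y}
Y=\nu s^2-\delta\av{a(\rho w_1-\varphi P'(r)/U)}+O\bigl(\delta^3(s+s^2)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the weighted energy.} Subtracting the profile equation from the
momentum equation gives
\begin{equation}\label{weq}
\rho D_tw+\nabla(P-P(r))=\Div\St-U'\bigl(\varphi U+\rho w_1-\rho\dot X\bigr)e_1 .
\end{equation}
We multiply by $w$ and add \eqref{Pi}. As $D_tr=-(u_1-\dot X)rU'/U$, we obtain
\[
\eta_t+\Div\bigl(\eta u+(P-P(r))w\bigr)=w\cdot\Div\St
-U'\Bigl[\fq+\varphi w_1\Bigl(U-\frac{P'(r)}U\Bigr)\Bigr]
+\dot XU'\Bigl[\rho w_1-\frac{\varphi P'(r)}U\Bigr].
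\]
Let $Y_0$ be the sum of the first two terms in \eqref{Y}. We integrate against
$a$, using $1-\nu\le a\le1$ and $U-P'(r)/U=O(\delta)$. This yields
\[
\ddt\int a\eta\dd\le\dot XY_0-\nu\av F+\delta\av\fq-(1-\nu)D
+C\delta^2\av{|\varphi||w|}+\delta\av{|\lambda-\lambda(r)||\Div w|}
+\nu\av{|w||\St|}.
\]
By \eqref{pw}, H\"older's inequality and $y'\ls\delta$,
\begin{equation}\label{hf}
\av{hf^2}\le C(s)|f|_{q_0}^2,\qquad
\av{h(\Div w)^2}+\av{|\St|^2/h}\ls\delta D+\delta^4s^2\ls\delta^2N .
\end{equation}
Thus the last three terms, and also $\nu D$, are bounded by $C(s)\nu\delta N$.

\emph{Step 2: the corrector.} Let $g_1=\rho g'(\rho)-g$ and $V=y'\Bg g$. The
mass equation and \eqref{Bdef} give
\[
g_t=-\Div(gUe_1)-g_1U'-\Div(gw)-g_1\Div w,\qquad
\frac{V_t}{y'}=\Bg g_t+\dot X\Bigl(\av ge_1-\Bg\frac{gy''}{y'}\Bigr).
\]
We collect the terms that do not involve $w$ in
\[
\ff=\delta\bigl(|\Bg g|+|\nabla\Bg g|+|\Bg\Div(gUe_1)|+|\Bg(g_1U')|\bigr)
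+|\Bg(gy''/y')|+\av g .
\]
Since $2q_0\kappa=\gamma$, we have $g^q+|g_1|^q\ls\eta$ for $1\le q\le2q_0$.
Lemma~\ref{LB} then gives $\av{\ff^q}\ls s^2$ for $q=2,q_0,2q_0$. Young's
inequality gives $h\ff^2\ls\ff^2+\eta+\ff^{q_0}$, and therefore
\begin{equation}\label{hff}
\av{h\ff^2}\ls s^2,\qquad \av{(|\varphi|+\rho|w|)\ff}\ls s^2 .
\end{equation}
In particular $|\mathcal J|\ls s^2/\delta\ls E$, which proves the first
assertion.

Next, $\mathcal J'=\int\rho D_tw\cdot V\dd+\int\rho w\cdot D_tV\dd$. Inserting
\eqref{weq}, we find
\[
\mathcal J'=\av{(P-P(r))g}+\dot XY_1+\mathcal R,\qquad
Y_1=\av{\rho U'(\Bg g)_1}+\av{\rho w\cdot(\av ge_1-\Bg(gy''/y'))},
\]
where
\[
|\mathcal R|\ls\av{|P-P(r)|}\av g
+\delta^{-1}\av{(|\St|+|\varphi|+\rho|w|+\rho|w|^2)\ff}
+\av{\rho|w|\,|\Bg(\Div(gw)+g_1\Div w)|}.
\]
By \eqref{hff}, $|Y_1|\ls s+s^2$. By \eqref{hf}, \eqref{hff} and
Lemmas~\ref{Lsob} and~\ref{LB},
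\[
|\mathcal R|\le\frac{C(s)}\delta\Bigl(s^2+s\delta\sqrt N
+s|w|_{2q_0}\bigl(|\ff|_{2q_0}+|g|_{2q_0}\bigr)+s|g_1|_{q_0}\sqrt D\Bigr)
\le\frac{C(s)}\delta N .
\]
Finally, $P-P(r)\ge cP$ on the support of $g$. Together with Step~1, this proves
\eqref{evol} with $Y=Y_0-\delta^3Y_1$.
\end{proof}

We now show that the gain $\delta^3\av{Pg}$, small as it is, controls the flux.
Let $z=w_1+c_*\varphi/\rho_-$. For constants $0<\eps_2\le\eps_1<1$, define
\[
\fg=\begin{cases}
z^2+w_2^2&\text{if }|\varphi|\le\eps_1\text{ and }|w|\le\eps_2,\\
\eta&\text{otherwise}.
\end{cases}
\]
Clearly $\fg\ls\eta$.

\begin{lemma}\label{Lflux}
There are $\eps_1,\eps_2$ and $\sigma\in(0,1/8)$, independent of $\delta$, such
that
\begin{equation}\label{evol2}
\mathcal E'\le\dot XY+\mathcal M-c\nu\av\fg
+\bigl(C(s)\nu\delta+C\delta^{3/8}s^{2-2\sigma}\bigr)N,
\end{equation}
where
$\mathcal M=\delta\av\fq-\frac{2\alpha}3\nu\av{w_1^3\one_{|w|\le\eps_2}}-D$.
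In addition,
\begin{equation}\label{tay}
\begin{aligned}
|\eta-\rho_-w_1^2|+|\fq-\alpha w_1^2|&\ls\fg+|w|\sqrt\fg+\delta\eta+|w|^3,\\
|a(\rho w_1-\varphi P'(r)/U)-2\rho_-w_1|&\ls\sqrt\fg+\fg+\nu|w|+|w|^2 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We first prove the pointwise inequality
\begin{equation}\label{Flow}
F\ge\tfrac{2\alpha}3w_1^3\one_{|w|\le\eps_2}+c\fg-C\delta\eta
-C\eta\min\{|w|,|w|^2\}.
\end{equation}
If $|\varphi|\le\eps_1$ and $|w|\le\eps_2$, Taylor's formula gives
\begin{gather*}
F=\frac{c_*\rho_-}2(z^2+w_2^2)+F_3+O(\delta\eta+\varphi^4+|w|^4),\\
F_3=\frac{\rho_-w_1+c_*\varphi}2|w|^2+\frac{\gamma c_*^2}{2\rho_-}\varphi^2w_1
+\frac{(\gamma-2)c_*^3}{6\rho_-^2}\varphi^3 .
\end{gather*}
At $z=w_2=0$ the cubic $F_3$ equals $\frac{2\alpha}3w_1^3$. Hence
$|F_3-\frac{2\alpha}3w_1^3|\ls\sqrt\fg\,(w_1^2+\fg)$. Since
$|w|^4\ls\eta|w|^2$, Young's inequality gives \eqref{Flow} if $\eps_1$ is small.
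If $|\varphi|>\eps_1$ and $|w|\le\eps_2$, then $|P-P(r)|+|w|^2\le C_{\eps_1}\eta$,
and \eqref{Flow} holds for $\eps_2$ small. If $|w|>\eps_2$, then $\eta\ge c$ by
\eqref{pw}, so $F\ge U\eta-C|w|\eta$. This proves \eqref{Flow}.

In the first region, \eqref{tay} follows from Taylor's formula and
$c_*\varphi=\rho_-(z-w_1)$. In the other two it follows from $\fg=\eta\ge c$ and
\eqref{pw}.

It remains to treat the last term of \eqref{Flow}. Where
$\rho^\kappa>\delta^{-3}(1+|w|)$, we have $g=\rho^\kappa$ and
$\eta\ls P+\rho^{1+2\kappa}\ls P$. There $\eta|w|\ls\delta^3Pg$. Elsewhere
$\eta\ls(\delta^{-3}(1+|w|))^{2+\gamma/\kappa}$, and with
$1/\sigma=24(2+\gamma/\kappa)$ this gives $\eta^\sigma\ls\delta^{-1/8}(1+|w|)$.
Consequently,
\[
\nu\av{\eta\min\{|w|,|w|^2\}}
\ls\nu\delta^3\av{Pg}+\delta^{3/8}\av{\eta^{1-\sigma}|w|^2}
\ls\nu\delta^3\av{Pg}+\delta^{3/8}s^{2-2\sigma}N .
\]
For small $\nu$ the first term is absorbed in \eqref{evol}, and \eqref{evol2}
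follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pcon}]
We claim that, for $\delta\le\delta_0$ and every $M$, there is $K=K(\delta,M)$
such that
\begin{equation}\label{claim}
\mathcal E'+c(D+\delta s^2)\le\dot XY+K(1+D)Y^2\qquad\text{whenever }E\le M .
\end{equation}
By \eqref{Y} and \eqref{pw}, $Y\ge\nu s^2-C\delta(s+s^2)$. We can therefore fix
$C_0\ge1$ such that $Y\ge\nu^3/2$ if $s>C_0\nu$. We distinguish three cases.

\emph{Case 1: $s>C_0\nu$.} We have $s^2\ls M$, and $N\le C_{\delta,M}(1+D)$ by
\eqref{poinc}. Hence \eqref{evol2} gives
$\mathcal E'+D+\delta s^2\le\dot XY+C_{\delta,M}(1+D)$. Since
$Y^2\ge\delta^3/4$, \eqref{claim} holds for $K$ large. This is the only place
where $M$ enters.

In the other two cases $s\le C_0\nu$. Then $N\asymp s^2+D/\delta$ by
Lemma~\ref{Lsob}, and the last term of \eqref{evol2} is $o(\delta N)$.

\emph{Case 2: $s\le C_0\nu$ and $D\ge C_1\delta^2$}, where $C_1\ge1$ is to be
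chosen. Here $\delta N\ls D$ and $\delta(\av\fq+s^2)\ls D/C_1$. By \eqref{pw},
\[
\nu\av{|w|^3\one_{|w|\le\eps_2}}\ls\nu\av{\eta^{3/4}|w|^{3/2}}
\ls\nu s^{3/2}N^{3/4}\ls\delta^{1/2}D^{3/4}\le C_1^{-1/4}D .
\]
So \eqref{claim} holds once $C_1$ is fixed large enough.

\emph{Case 3: $s\le C_0\nu$ and $D\le C_1\delta^2$.} Now $N\ls\delta$. The set
$\mathcal O=\{|\varphi|>\delta^{1/4}\}$ satisfies
$\av{\one_{\mathcal O}}\ls\delta^{-1/2}s^2=o(1)$. We remove its contribution
from the velocity by defining $v=v(x_1)$ through
\[
\av v=\av{w_1},\qquad
h_-\partial_1v=\mu\,\partial_1\bar w_1
+(\mu+\lambda(\rho_-))\,\overline{\one_{\mathcal O^c}\Div w}.
\]
On $\mathcal O^c$ we have $\lambda=\lambda(\rho_-)+o(1)$. Jensen's inequality
therefore gives
\begin{equation}\label{vD}
h_-\int_\R|\partial_1v|^2\,\mathrm dx_1\le(1+o(1))D .
\end{equation}
Since $\partial_1\bar w_1=\overline{\Div w}$, we have
$|\partial_1(\bar w_1-v)|\le\overline{\one_{\mathcal O}|\Div w|}$. Then
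\eqref{ker} and \eqref{yprime} yield
\[
|\bar w_1-v|_4\ls\sqrt{D/\delta}\,
\av{\one_{\mathcal O}(y(1-y))^{-1/2}}^{1/2}
\ls\sqrt N\,\av{\one_{\mathcal O}}^{1/6}.
\]
Thus $|w_1-v|_4=o(\sqrt N)$. Put $\mathcal G=\av\fg\ls N$. From \eqref{tay} and
Lemma~\ref{Lsob} we infer
\begin{equation}\label{cmp}
|s^2-\rho_-\av{v^2}|+|\av\fq-\alpha\av{v^2}|\ls\sqrt{N\mathcal G}+o(N),\qquad
\av{w_1^3\one_{|w|\le\eps_2}}=\av{v^3}+o(\nu N).
\end{equation}
For the last relation we used $\av{|w|^3\one_{|w|>\eps_2}}\ls N^2$ and
$\sqrt N\ls\nu$.

Let $W=-v/\nu$, regarded as a function of $y$. Then $\av{W^2}\ls1$, and
\eqref{Y}, \eqref{tay} and \eqref{cmp} give
\begin{align*}
Y&=\rho_-\nu^3\av{W^2+2W}+O(\delta\sqrt{\mathcal G})+o(\delta\sqrt N),\\
\mathcal M&\le\alpha\delta^2\av{W^2+\tfrac23W^3}-D
+C\delta\sqrt{N\mathcal G}+o(\delta N).
\end{align*}
By \eqref{vD} and \eqref{yprime},
$\alpha\delta^2\int_0^1y(1-y)|W_y|^2\dy\le(1+o(1))D$. Lemma~\ref{LKV} applies
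with $\kappa_0$ independent of $\delta$, and it gives
\begin{align*}
\mathcal M&\le C\delta^2\av{W^2+2W}^2-\kappa_0\bigl(\alpha\delta\av{v^2}+D\bigr)
+C\delta\sqrt{N\mathcal G}+o(\delta N)\\
&\le C\delta^{-1}Y^2-c(\delta s^2+D)+C\delta^{3/4}\mathcal G+o(\delta N).
\end{align*}
In the second line we used \eqref{cmp} and
$\delta\sqrt{N\mathcal G}\le\delta^{3/4}\mathcal G+\delta^{5/4}N$. The term
$C\delta^{3/4}\mathcal G$ is absorbed by $-c\nu\mathcal G$ in \eqref{evol2}.
This completes the proof of \eqref{claim}.

Now take $M=1+8E(0)$, and use Peano's theorem to solve
\[
\dot X=-K(1+D)Y,\qquad X(0)=0 .
\]
As long as $E\le M$, \eqref{claim} and Lemma~\ref{Levol} give the first
inequality in \eqref{con}. Hence $E$ never reaches $M$. The second inequality
follows from $|Y|\ls s+s^2$. It shows that $X$ stays bounded on bounded time
intervals, so $X$ extends to all of $[0,T^*)$.
\end{proof}

\section{The a priori estimates}\label{S4}

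In this section and the next, $(r,U)$ is either of the two waves, and we assume
that on $[0,T^*)$
\begin{equation}\label{H}
\begin{gathered}
M^{-1}\le r\le M,\qquad |U|+\|\partial_1(r,U)\|_{L^1\cap L^\infty}\le M,\\
\|r_t\|_2\le M(1+D),\qquad E(t)+\int_0^tD\dt\le M .
\end{gathered}
\end{equation}
Constants may now depend on $M$ and on the data, but not on time. Put
$Z=\sqrt{1+D}$. By \eqref{pw}, \eqref{poinc} and Lemma~\ref{Lineq},
\begin{equation}\label{Z}
\|w\|_{H^1}+\|\nabla u\|_2+\|\sqrt h\,d\|_2\ls Z,\qquad
\sup_n\|u\|_{L^q(\Omega_n)}\ls\sqrt q\,Z\quad(2\le q<\infty).
\end{equation}
We fix $t_*<T^*$ and a number $R\ge e$ such that $\rho\le R$ on $[0,t_*]$. The
lemmas below hold on $[0,t_*]$, with constants independent of $R$ and $t_*$.

Let $\chi$ be a smooth radial cutoff that equals $1$ near the origin and is
supported in $\{|x|<1/4\}$. For $0<\ell\le1$ set
$\Gamma_\ell(x)=\chi(x/\ell)\,x/(2\pi|x|^2)$. For a vector field $v$, we write
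$\Gamma_\ell*v=\sum_i(\Gamma_\ell)_i*v_i$. Then
\begin{equation}\label{Gam}
\Gamma_\ell*\nabla f=f-S_\ell*f,\qquad \Gamma_\ell*\nabla^\perp f=0,
\end{equation}
where $S_\ell=\ell^{-2}S_1(\cdot/\ell)$ and $S_1\in C_c^\infty$.

The first lemma is a time-uniform version, near a planar wave, of the moment
bounds in \cite[Lemma~3.2]{LLY}. The transport equation behind it goes back to
\cite{VK,Lions}.

\begin{lemma}\label{Lmom}
For every $\eps>0$, we have $\|P-P(r)\|_2^2+\|P-P(r)\|_4^2\le C_\eps R^\eps$.
\end{lemma}

\begin{proof}
Let $p=4\gamma$, $n_p=\|\rho\one_{\rho>2M}\|_p$ and $\Lambda=\sqrt{\log R}$.
Since $E\le M$, it suffices by interpolation to prove that $n_p\le C_\eps R^\eps$
for all $\eps>0$.

Set $\psi=\Gamma_1*(\rho u)$ and $T_{ij}=\partial_i(\Gamma_1)_j*$. The momentum
equation, \eqref{Gam} and $D_t\theta=-hd$ give
\begin{equation}\label{transp}
D_t(\theta+\psi)+P=\mathcal C-S_1*(hd-P),\qquad
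\mathcal C=[u_i,T_{ij}](\rho u_j).
\end{equation}
By \eqref{pw} and \eqref{Z}, $\|S_1*(hd-P)\|_\infty\ls Z$.

To estimate $\psi$, we split $\rho u$ into three parts. The field $rUe_1$
contributes a function bounded in $L^2\cap L^\infty$, because $\Gamma_1$ is odd.
The field $(\rho u-rUe_1)\one_{\rho\le2M}$ is bounded in $L^2$. The remaining
part is $\sqrt\rho\,\one_{\rho>2M}$ times a field bounded in $L^2$. Its norm is
therefore at most $C$ in $L^{2\gamma/(\gamma+1)}$ and at most $Cn_p^{1/2}$ in
$L^{2p/(p+1)}$. As $\Gamma_1\in L^q$ for all $q<2$, Young's inequality gives
\begin{equation}\label{psi}
\|\psi\|_2\ls1,\qquad \|\psi\|_{p-1}+\|\psi\|_p\ls1+n_p^{1/2},\qquad
\int\rho|\psi|^{p-1}\dd\ls1+n_p^{(p+1)/2}.
\end{equation}

With $q=2p+\log R$, H\"older's inequality and \eqref{Z} give
\[
\|\rho u\|_{L^p(\Omega_n)}\le
R^{p/q}\|\rho\|_{L^p(\Omega_n)}^{1-p/q}\|u\|_{L^q(\Omega_n)}\ls\Lambda Z(1+n_p).
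\]
The $T_{ij}$ are Calder\'on--Zygmund operators with kernels supported in
$\{|x|<1/4\}$. We apply the commutator theorem \cite{CRW} and the embedding
$H^1\subset\mathrm{BMO}$ on
$\Omega_n^*=\Omega_{n-1}\cup\Omega_n\cup\Omega_{n+1}$. For $q\in\{p-1,p\}$ this
gives
$\|\mathcal C\|_{L^q(\Omega_n)}\ls\|\nabla u\|_{L^2(\Omega_n^*)}\|\rho u\|_{L^p(\Omega_n^*)}$.
Summing over $n$, we get
\begin{equation}\label{comm}
\|\mathcal C\|_{p-1}+\|\mathcal C\|_p\ls\Lambda Z^2(1+n_p),\qquad
\int\rho|\mathcal C|^{p-1}\dd\ls(\Lambda Z^2)^{p-1}(1+n_p)^p .
\end{equation}

For a level $k\ge1+|\theta(2M)|$, put
\[
f=(\theta+\psi-k)_+,\qquad \Psi=k^p+\int\rho f^{p-1}\dd .
\]
The constants below do not depend on $k$. Since
$\{f>0\}\subset\{\rho>2M\}\cup\{|\psi|>1\}$, we have $\int_{f>0}\rho\dd\ls1$.
Since $\beta\ge1$, we have $\rho\ls f+|\psi|+k$, and \eqref{psi} yields
$n_p^p\ls\Psi$. Multiplying \eqref{transp} by $(p-1)\rho f^{p-2}$ and using
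\eqref{comm}, we arrive at
\[
\Psi'+\int\rho Pf^{p-2}\dd\le C\Lambda(1+D)\Psi .
\]
Moreover, $f\le(\theta-k)_++|\psi|$ and $(\theta-k)_+\ls k^{1-\gamma/\beta}P$.
Hence \eqref{psi} and Young's inequality give
\[
\Psi\ls k^{1-\gamma/\beta}\int\rho Pf^{p-2}\dd+k^p .
\]
Because $\gamma>\beta$, we may choose $k$ so that $k^{\gamma/\beta-1}$ is a
large fixed multiple of $\Lambda$. Then
$\Psi'+\Psi\le C\Lambda D\Psi+C\Lambda k^p$ and $\Psi(0)\ls k^p$. By Gronwall's
inequality and \eqref{H}, $\Psi\ls\Lambda k^pe^{C\Lambda}\le C_\eps R^\eps$.
\end{proof}

From now on $\eps=\frac12\min\{1,\gamma-1\}$. The effective viscous flux
$G=hd-(P-P(r))$ satisfies
\begin{equation}\label{G}
\nabla G+\mu\nabla^\perp\omega=\rho\dot u+\nabla P(r),\qquad
D_t\theta+P-P(r)=-G .
\end{equation}
Define
\[
A^2=\int\Bigl(\mu\omega^2+\frac{G^2}h\Bigr)\dd,\quad
B=\|\sqrt\rho\,\dot u\|_2,\quad I=\int u_1\partial_1P(r)\dd,\quad
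\varrho(t)=\max\{e,\|\rho(t)\|_\infty\}.
\]
We have $|I|\ls Z$. By Lemma~\ref{Lmom}, $A^2\ls Z^2+R^\eps$ and
$Z^2\ls A^2+R^\eps$. For a large fixed constant $C_2$, the quantities
\[
H^2=A^2+2I+C_2R^\eps,\qquad \Phi=H^2+B^2
\]
therefore satisfy $H\ge1$ and
\begin{equation}\label{HZ}
A^2+Z^2+R^\eps\ls H^2\ls D+R^\eps .
\end{equation}
The next two inequalities are of the type introduced by Hoff \cite{Hoff} and
Desjardins \cite{Des}. We follow the treatment in
\cite[Lemmas~3.3 and~3.4]{LLY}.

\begin{lemma}\label{Llog}
We have
\begin{gather}
\|G\|_{H^1}+\|\omega\|_{H^1}\ls H+\sqrt\varrho\,B,\label{GH1}\\
(H^2)'+B^2\le C\varrho\log\varrho\;Z^2H^2,\label{log1}\\
\Phi'+\mu\|\nabla\dot u\|_2^2\le CR^{4\gamma}H^2\Phi .\label{log2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{G}, $\|\nabla G\|_2+\|\nabla\omega\|_2\ls1+\sqrt\varrho\,B$. By
\eqref{pw}, $\|\sqrt h\,G\|_2\ls\|G\|_2+\|G\|_{q_0}\ls\|G\|_{H^1}$. Hence
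$\|G\|_2^2\le A\|\sqrt h\,G\|_2\ls A\|G\|_{H^1}$, and \eqref{GH1} follows.

We multiply the first equation in \eqref{G} by $2\dot u$ and use
\begin{gather*}
\Div\dot u=D_td+d^2-2\det\nabla u,\qquad \curl\dot u=D_t\omega+\omega d,\\
hD_td=D_tG+\beta\lambda d^2-\gamma Pd-D_tP(r).
\end{gather*}
The result is
\begin{multline*}
(A^2)'+2B^2+2\int\dot u_1\partial_1P(r)\dd\\
=\int\Bigl[4G\det\nabla u-\mu\omega^2d
+\Bigl(1+\frac{\beta\lambda}h\Bigr)\Bigl(\frac{G^2}h-2Gd\Bigr)d
+\frac{2G}h\bigl(\gamma Pd+D_tP(r)\bigr)\Bigr]\dd .
\end{multline*}
By \eqref{H} and \eqref{Z}, $\|D_tP(r)\|_2\ls Z^2$ and
\[
\Bigl|\int\dot u_1\partial_1P(r)\dd-I'\Bigr|
=\Bigl|\int\bigl(\partial_tP(r)\,\partial_1u_1
+\partial_1P(r)\,u\cdot\nabla u_1\bigr)\dd\Bigr|\ls Z^3 .
\]
Also, $|Gd|+|G||P-P(r)|/h\ls G^2/h+|P-P(r)|^2$. Lemmas~\ref{Lineq}
and~\ref{Lmom} thus give
\begin{equation}\label{pre}
(H^2)'+2B^2\le CZ\bigl(Z\|G\|_{H^1}+\|\omega\|_4^2+\|G^2/h\|_2+H^2\bigr).
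\end{equation}
We have $\|\omega\|_4^2\ls A\|\omega\|_{H^1}$ and
$\|G\|_2\ls\varrho^{\beta/2}A$. With $\vartheta=1/(2\log\varrho)$, H\"older's
inequality and Lemma~\ref{Lineq} give
\[
\|G^2/h\|_2\ls A^{1-\vartheta}\|G\|_{2(1+\vartheta)/\vartheta}^{1+\vartheta}
\ls\vartheta^{-1/2}A^{1-\vartheta}\|G\|_2^\vartheta\|G\|_{H^1}
\ls\sqrt{\log\varrho}\,A\|G\|_{H^1}.
\]
So the right-hand side of \eqref{pre} is at most
$C\sqrt{\log\varrho}\,ZH(H+\sqrt\varrho\,B)$, and \eqref{log1} follows.

Next we write the momentum equation as $\rho\dot u_i=\partial_j\Sigma_{ij}$,
where $\Sigma=\mu\nabla u+((\mu+\lambda)d-P)\mathrm{Id}$. Applying $D_t+d$ gives
\[
\rho D_t\dot u_i
=\partial_j\bigl(D_t\Sigma_{ij}+d\,\Sigma_{ij}-\Sigma_{il}\partial_lu_j\bigr)
=\mu\Delta\dot u_i+\partial_i\bigl((\mu+\lambda)\Div\dot u\bigr)
+\partial_j\mathsf R_{ij},
\]
with $|\mathsf R|\ls h|\nabla u|^2+P|\nabla u|$. We test this equation with
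$\dot u\in L^2_tH^1$ and get
\[
(B^2)'+\mu\|\nabla\dot u\|_2^2\le CR^{2\gamma}\bigl(\|\nabla u\|_4^4+Z^2\bigr).
\]
Finally,
\begin{equation}\label{u4}
\|\nabla u\|_4^4\ls\|G\|_4^4+\|\omega\|_4^4+\|P-P(r)\|_4^4\ls R^{\beta+1}H^2\Phi .
\end{equation}
Adding \eqref{log1}, we obtain \eqref{log2}.
\end{proof}

The last lemma is a variant of the potential inequality of
\cite[Lemma~3.2]{FJLL}.

\begin{lemma}\label{LG}
We have
\[
\|G\|_\infty\ls\sqrt{R\log R}\;\Phi^{1/2}
+R^{-3\gamma}H\,\frac{\|\nabla\dot u\|_2}{\Phi^{1/2}} .
\]
\end{lemma}

\begin{proof}
Fix $x\in\Omega$ and $0<\ell\le\ell_1\le1$. Let $\mathbb D$ be the disc with
center $x$ and radius $\ell/4$. Let $v_0$ be the mean of $\dot u$ over
$\mathbb D$, and let $m_0=\int_{\mathbb D}\rho$. Since $\rho\le R$,
rearrangement and the Sobolev--Poincar\'e inequality give
\begin{gather*}
\int_{\mathbb D}\frac{\rho(\xi)}{|x-\xi|}\,\mathrm d\xi\ls\sqrt{Rm_0},\qquad
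\sqrt{m_0}\,|v_0|\ls B+\sqrt R\,\ell\|\nabla\dot u\|_2,\\
\int_{\mathbb D}\frac{\rho|\dot u-v_0|}{|x-\xi|}\,\mathrm d\xi
\ls R\ell^{1/2}\|\dot u-v_0\|_{L^4(\mathbb D)}\ls R\ell\|\nabla\dot u\|_2 .
\end{gather*}
By \eqref{Gam} and \eqref{G},
\[
G=\Gamma_\ell*(\rho\dot u+\nabla P(r))
+(\Gamma_{\ell_1}-\Gamma_\ell)*\nabla G+S_{\ell_1}*G .
\]
Therefore
\[
|G(x)|\ls1+\sqrt R\,B+R\ell\|\nabla\dot u\|_2
+\sqrt{1+\log(\ell_1/\ell)}\,\|\nabla G\|_2+\ell_1^{-1}\|G\|_2 .
\]
Choose $\ell=R^{-4\gamma}H\Phi^{-1/2}$ and
$\ell_1=\min\{1,R^\beta H\Phi^{-1/2}\}$, so that $\log(\ell_1/\ell)\ls\log R$.
The last term is at most $C\sqrt{R\Phi}$. This follows from \eqref{GH1} if
$\ell_1=1$, and from $\|G\|_2\ls R^{\beta/2}H$ otherwise. Using \eqref{GH1} for
$\nabla G$ finishes the proof.
\end{proof}

\section{Uniform upper bound for the density}\label{S5}

We now carry out the level-crossing argument of \cite[Section~4]{LLY} on short
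time windows.

\begin{proposition}\label{Pden}
Under \eqref{H}, $\sup_{t<T^*}\|\rho(t)\|_\infty\le C$, with $C$ independent of
$T^*$.
\end{proposition}

\begin{proof}
Let $R_j=2^jR_0$, where $R_0=\max\{e,2M,\|\rho_0\|_\infty\}$. Put $t_0=0$. For
each level $j\ge1$ that is reached, let $t_j$ be the first time at which
$\|\rho\|_\infty=R_j$, and set
\[
E_j=\int_{t_{j-1}}^{t_j}D\dt,\qquad Q_j=R_j^{-\eps}+\sum_{i=1}^j2^{i-j}E_i .
\]
By \eqref{H}, $\sum_jQ_j\le C$. We shall prove that
\begin{equation}\label{cost}
\frac1{\log R_j}\le CQ_j .
\end{equation}
The series $\sum_j1/\log R_j$ diverges, so \eqref{cost} bounds the number of
levels that are reached, and the proposition follows.

Fix $j$ and apply Section~\ref{S4} with $t_*=t_j$ and $R=R_j$. Put $L=\log R$,
$\tau=R^{-2\eps}$, and $J_i=[t_j-i\tau,t_j]\cap[0,\infty)$ for $i=1,2,3$. By
\eqref{HZ}, $\int_{J_3}H^2\dt\ls1$. Hence there is $t'\in J_3$ with
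$t'\le\min J_2$ and $H^2(t')\ls R$; if $t_j\le3\tau$, we take $t'=0$. We divide
\eqref{log1} by $H^2$ and integrate from $t'$. Since $\varrho\le R_i$ on
$[t_{i-1},t_i]$, we get
\begin{equation}\label{w1}
\sup_{J_2}\log H^2+\int_{J_2}\frac\Phi{H^2}\dt
\ls L+RL\tau+L\sum_{i=1}^jR_iE_i\ls RLQ_j .
\end{equation}
As $RLQ_j\ls R^2$, there is $t''\in J_2$ with $t''\le\min J_1$ and
$\log\Phi(t'')\ls R^2$; if $t_j\le2\tau$, we take $t''=0$. Dividing \eqref{log2}
by $\Phi$ and integrating from $t''$ gives
\begin{equation}\label{w2}
\int_{J_1}\frac{\|\nabla\dot u\|_2^2}\Phi\dt\ls R^{4\gamma}.
\end{equation}
On $J=J_1\cap[t_{j-1},t_j]$ we have
$\int_JH^2\dt\ls E_j+R^\eps\tau\le Q_j$. By Lemma~\ref{LG}, \eqref{w1},
\eqref{w2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{w3}
\int_J\|G\|_\infty\dt\ls\sqrt{Q_j}\,\bigl(RL\sqrt{Q_j}+R^{-\gamma}\bigr)
\ls RLQ_j .
\end{equation}

Take a particle whose density at time $t_j$ equals $R$, and let $s_j$ be the
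last earlier time at which its density is $R/2$. Then $s_j\ge t_{j-1}$. We
integrate the second equation in \eqref{G} along its path over
$[\max\{s_j,t_j-\tau\},t_j]\subset J$. On this interval
$P-P(r)\ge cR^\gamma$, and the increment of $\theta$ is nonnegative. If
$s_j\ge t_j-\tau$, this increment is $\theta(R)-\theta(R/2)\ge cR$. Otherwise
the pressure contributes at least $cR^\gamma\tau\ge cR$. In both cases
$\int_J\|G\|_\infty\dt\ge cR$. Together with \eqref{w3}, this is \eqref{cost}.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S6}

Let $[0,T^*)$ be the maximal interval of existence of the solution given by
Lemma~\ref{Lloc}.

\medskip
\emph{Step 1: verification of \eqref{H}.} For the shock, \eqref{H} follows from
Proposition~\ref{Pcon}, because $r_t=-\dot X\partial_1r$.

For the rarefaction wave we put $X\equiv0$ and let $(r,U)$ be the smooth simple
wave of \cite{MN86} (see also \cite{LW}), whose characteristic speed solves
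Burgers' equation with a $\tanh$ profile as initial value. It solves the Euler
equations, satisfies $\partial_1U\ge0$, and approaches $(\rho^r,u^r)(x_1/t)$
uniformly as $t\to\infty$. For $1\le q\le\infty$ it obeys
\[
\|(\partial_t,\partial_1)(r,U)\|_q\ls(1+t)^{-1+1/q},\qquad
\|\partial_1^2(r,U)\|_q\ls(1+t)^{-1}.
\]
The momentum equation and \eqref{Pi} give
\begin{align*}
E'+D+\int\fq\,\partial_1U\dd
&=\int\bigl[w_1\partial_1(h(r)\partial_1U)
-(\lambda-\lambda(r))\partial_1U\Div w\bigr]\dd\\
&\le C(1+t)^{-1}\bigl(\|\bar w\|_\infty+\sqrt{ED}\bigr).
\end{align*}
If $\ell\ge C(1+E)$, then $\rho\ge r/2$ on at least half of
$[x_1,x_1+\ell]\times\T$. The $L^2$ norm of $w-\bar w(x_1)$ on this rectangle is
at most $C\ell\sqrt D$. Hence $\|\bar w\|_\infty\ls\sqrt{E/\ell}+\sqrt{\ell D}$.
The choice $\ell=C(1+E)\sqrt{1+t}$ leads to
\[
E'+\tfrac12D\le C(1+t)^{-5/4}(1+E),
\]
and \eqref{H} follows from Gronwall's inequality. From here on we treat both
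waves together.

\medskip
\emph{Step 2: global existence.} By Proposition~\ref{Pden}, the estimates of
Section~\ref{S4} hold on $[0,T^*)$ with one fixed $R$. By \eqref{HZ}, the
integrals of $H^2$ over unit time intervals are uniformly bounded. We apply the
uniform Gronwall lemma, first to \eqref{log1} and then to \eqref{log2}. With
\eqref{GH1}, \eqref{u4}, \eqref{poinc} and \eqref{G}, this gives
\begin{equation}\label{unif}
\begin{gathered}
D+B+\|w\|_{H^1\cap W^{1,4}}+\|(G,\omega)\|_{H^1}\le C,\\
\int_t^{\min\{t+1,T^*\}}\bigl(\|\dot u\|_{H^1}^2
+\|(G,\omega)\|_{W^{1,4}}^2\bigr)\dt\le C .
\end{gathered}
\end{equation}
Suppose that $T^*<\infty$. In the rest of this step, constants may depend on
$T^*$. The second equation in \eqref{G} bounds $\theta$ from below, so
$\rho\ge c>0$. Differentiating that equation, we obtain for $q=2,4$
\[
\ddt\|\nabla\theta\|_q\le C(1+\|\nabla u\|_\infty)\|\nabla\theta\|_q
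+C(1+\|\nabla G\|_q).
\]
Let $\Xi=e+\|(G,\omega)\|_{W^{1,4}}$, which belongs to $L^2(0,T^*)$. Since
$h\nabla d=\nabla G+\nabla(P-P(r))-d\nabla h$, Lemma~\ref{Lineq} gives
\[
\|\nabla^2u\|_4\ls\Xi\,(1+\|\nabla\theta\|_4),\qquad
\|\nabla u\|_\infty\ls\Xi^2\log(e+\|\nabla\theta\|_4).
\]
Gronwall's inequality now bounds $\|\nabla\rho\|_4$, then
$\int_0^{T^*}\|\nabla u\|_\infty\dt$, and then $\|\nabla\rho\|_2$. The formula
for $\nabla d$ and \eqref{unif} bound $\|\nabla^2u\|_2$. As $X$ is bounded on
$[0,T^*)$, all norms in \eqref{reg0} stay bounded. By Lemma~\ref{Lloc}, this
contradicts the maximality of $T^*$. Thus $T^*=\infty$.

\medskip
\emph{Step 3: convergence of the velocity.} By \eqref{con} and \eqref{unif},
$\dot X\in L^2\cap L^\infty(0,\infty)$. The function
$w_t=\dot u-u\cdot\nabla u-U_te_1$ is bounded in $L^2(t,t+1;L^2)$, uniformly in
$t$. Since $w$ is bounded in $W^{1,4}$, it is uniformly continuous in time with
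values in $L^\infty$. By \eqref{modes} and \eqref{unif},
$\|w\|_\infty\ls\|w\|_4^{1/2}\ls D^{1/16}$. As $D$ is integrable, we conclude
that $\|w(t)\|_\infty\to0$.

\medskip
\emph{Step 4: the flux along particle paths.} Put $G_1=G-h(r)\partial_1U$. We
claim that
\begin{equation}\label{mean}
\sup_{0\le\tau\le1}\Bigl|\int_t^{t+\tau}G_1(x(t'),t')\,\mathrm dt'\Bigr|\to0
\qquad(t\to\infty),
\end{equation}
uniformly over particle paths $x(\cdot)$. Take any times $t_n\to\infty$, numbers
$\tau_n\in[0,1]$ and paths $x_n$. Translate space and time so that
$(x_n(t_n),t_n)$ becomes the origin. Along a subsequence, the following hold on
$\Omega\times[0,1]$.
\begin{itemize}
\item The waves $(r,U)$ and their $x_1$-derivatives converge locally uniformly.
The limit $(r_\infty,U_\infty)$ does not depend on time, and it is a constant
state or a translate of the shock profile.
\item The velocities converge locally uniformly to $U_\infty e_1$, and the
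vorticities tend to zero in $L^2$. The paths converge uniformly, and $\tau_n$
converges.
\item The densities converge weakly-$*$ in $L^\infty$ to some $\rho_\infty$, and
$G_1\rightharpoonup G_\infty$ in $L^2(0,1;L^2\cap W^{1,4})$.
\end{itemize}
We pass to the limit in the mass equation and in
\[
(\rho u)_t+\Div(\rho u\otimes u)
=\nabla G_1+\mu\nabla^\perp\omega+\nabla\bigl(h(r)\partial_1U-P(r)\bigr).
\]
Using \eqref{profile}, we find
$\nabla G_\infty=(\rho_\infty-r_\infty)U_\infty U_\infty'e_1$. The right-hand
side vanishes. For the rarefaction wave this holds because $U_\infty'=0$. For
the shock it holds because $\|\varphi\,\partial_1U\|_2^2\ls s^2$ is integrable
in time. Since $G_\infty\in L^2$, we get $G_\infty=0$.

The translates of $G_1$ are bounded in $L^2(0,1;C^{1/2})$. So in the integral in
\eqref{mean} we may replace $x_n$ and $\tau_n$ by their limits, with an error
that tends to zero. What remains is a fixed bounded linear functional on
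$L^2(0,1;W^{1,4})$, applied to a weakly null sequence. This proves \eqref{mean}.

\medskip
\emph{Step 5: convergence of the density.} Let $\zeta=\theta(\rho)-\theta(r)$.
Since $r_t+\partial_1(rU)=-\dot X\partial_1r$, equation \eqref{G} gives
\[
D_t\zeta+P-P(r)=\mathfrak e,\qquad
\mathfrak e=-G_1-\theta'(r)(w_1-\dot X)\partial_1r .
\]
Let $\epsilon(t)$ be the supremum of $|\int_t^{t+\tau}\mathfrak e|$ over all
particle paths and all $\tau\in[0,1]$. By Steps~3 and~4, $\epsilon(t)\to0$. The
difference $P-P(r)$ has the sign of $\zeta$, and
$|P-P(r)|\ge c\min\{|\zeta|,1\}$.

Fix $\epsilon_0\in(0,1)$, and let $t$ be so large that
$\epsilon(t)\le\epsilon_0/2$. Along a path, on the interval $[t,t+1]$, the
quantity $|\zeta-\int_t^{\,\cdot}\mathfrak e|$ decreases at rate at least
$c\epsilon_0/2$ whenever it exceeds $\epsilon_0$. Therefore
\[
\|\zeta(t+\tau)\|_\infty\le
\max\bigl\{\|\zeta(t)\|_\infty-c\epsilon_0\tau/2,\ \epsilon_0\bigr\}+\epsilon(t),
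\qquad 0\le\tau\le1 .
\]
Since $\|\zeta(t)\|_\infty$ is finite for each $t$, iteration gives
$\limsup_{t\to\infty}\|\zeta(t)\|_\infty\le\epsilon_0$. As $\epsilon_0$ is
arbitrary, $\|\rho-r\|_\infty\to0$. In particular, $\rho$ has a positive lower
bound that is uniform in time. For the shock we also obtain $s\to0$, and then
$\dot X\to0$ by \eqref{con} and \eqref{unif}. Both theorems are proved. \qed

\appendix
\section{Proof of Lemma \ref{LB}}\label{SA}

On functions with zero mean in $x_2$, the operator $\Delta^{-1}$ is convolution
with
\[
\frac1{4\pi}\log\bigl(2\cosh2\pi x_1-2\cos2\pi x_2\bigr)-\frac{|x_1|}2 .
\]
All derivatives of this kernel are $O(e^{-2\pi|x_1|})$ for $|x_1|\ge1$. Together
with the local Calder\'on--Zygmund estimate, this gives
\begin{equation}\label{green}
\|\nabla\Delta^{-1}(f-\bar f)\|_{W^{1,p}(\Omega_n)}
\le C_p\sum_{l\in\mathbb Z}e^{-|n-l|}\|f\|_{L^p(\Omega_l)},\qquad 1<p<\infty .
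\end{equation}
Let $y_n'$ be the value of $y'$ at $x_1=n$. By \eqref{yprime}, $y'\asymp y_n'$
on $\Omega_n$, and $y_l'/y_n'\le e^{C\delta|n-l|}$. Define
\[
|f|_{p,q}=\Bigl(\sum_ny_n'\|f\|_{L^p(\Omega_n)}^q\Bigr)^{1/q},
\qquad\text{so that}\quad |f|_{q,q}\asymp|f|_q .
\]
Write $\Bg=\Bg_0+\Bg_1$, according to the two terms in \eqref{Bdef}. For small
$\delta$, \eqref{green} and the discrete Young inequality give
\begin{equation}\label{B1}
|\Bg_1f|_{p,q}+|\nabla\Bg_1f|_{p,q}\le C_{p,q}|f|_{p,q}.
\end{equation}

Let $f^\sharp$ be the step function equal to $\|f\|_{L^1(\Omega_n)}$ on
$\Omega_n$. Then $|\av f|\ls|f^\sharp|_q$. Where $y\le1/2$, \eqref{yprime} gives
\[
|\Bg_0f|\ls\frac1\delta\Bigl(|\av f|+f^\sharp+\frac1y\int_0^yf^\sharp\dy\Bigr).
\]
Where $y\ge1/2$ we integrate from $+\infty$ instead and obtain the symmetric
bound. Hardy's inequality then yields
\begin{equation}\label{B0}
|\Bg_0f|_q\le C_q\delta^{-1}|f|_{1,q}.
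\end{equation}
Since $\partial_1\Bg_0f=(\bar f-\av f)e_1-(y''/y')\Bg_0f$, the first estimate of
the lemma follows from \eqref{B0} and from \eqref{B1} with $p=q$.

For the second estimate we use $y'\Div v=\Div(y'v)-y''v_1$, which gives
\[
\Bg\Div v=\bar v_1e_1+\frac1{y'}\nabla\Delta^{-1}\Div\bigl(y'(v-\bar v)\bigr)
-\Bg\bigl(v_1y''/y'\bigr).
\]
The middle term is a sum of terms $\partial_i(y'\Bg_1v_i)/y'$, so it is bounded
by \eqref{B1}. The last term is bounded by the first estimate.

Finally, let $q>2$ and $1/p=1/2+1/q$, so that $p>1$. H\"older's inequality gives
$|f\tilde f|_{p,q}\ls|f|_q\|\tilde f\|_2$. Since
$W^{1,p}(\Omega_n)\subset L^q(\Omega_n)$, the third estimate follows from
\eqref{B1} and \eqref{B0}. \qed

\begin{thebibliography}{99}\small
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, Remarks on the breakdown of smooth
solutions for the 3-D Euler equations, Comm. Math. Phys. 94 (1984), 61--66.
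\bibitem{CCVW} G. Chen, J. Cheng, A. F. Vasseur, Y. Wang, Uniqueness and
stability of planar shock wave to 2D compressible Euler equations in the
vanishing viscosity limit of compressible Navier--Stokes equations,
arXiv:2610.10341.
\bibitem{CCK} Y. Cho, H. J. Choe, H. Kim, Unique solvability of the initial
boundary value problems for compressible viscous fluids, J. Math. Pures Appl. 83
(2004), 243--275.
\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, Compensated
compactness and Hardy spaces, J. Math. Pures Appl. 72 (1993), 247--286.
\bibitem{CRW} R. Coifman, R. Rochberg, G. Weiss, Factorization theorems for
Hardy spaces in several variables, Ann. of Math. 103 (1976), 611--635.
\bibitem{Des} B. Desjardins, Regularity of weak solutions of the compressible
isentropic Navier--Stokes equations, Comm. Partial Differential Equations 22
(1997), 977--1008.
\bibitem{FHL} J. Fan, X. Huang, M. Lei, Global strong solvability of the
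two-dimensional compressible Navier--Stokes equations for large initial data,
arXiv:2611.29893.
\bibitem{FJLL} X. Fan, S. Jiang, J. Li, B. L\"u, Global strong solutions and
large-time behavior for the two-dimensional compressible flow with general bulk
viscosity, arXiv:2611.20577.
\bibitem{Hoff} D. Hoff, Global solutions of the Navier--Stokes equations for
multidimensional compressible flow with discontinuous initial data,
J. Differential Equations 120 (1995), 215--254.
\bibitem{HL} X. Huang, J. Li, Existence and blowup behavior of global strong
solutions to the two-dimensional barotropic compressible Navier--Stokes system
with vacuum and large initial data, J. Math. Pures Appl. 106 (2016), 123--154.
\bibitem{KV} M.-J. Kang, A. F. Vasseur, Contraction property for large
perturbations of shocks of the barotropic Navier--Stokes system, J. Eur. Math.
Soc. 23 (2021), 585--638.
\bibitem{KVW} M.-J. Kang, A. F. Vasseur, Y. Wang, Time-asymptotic stability of
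composite waves of viscous shock and rarefaction for barotropic Navier--Stokes
equations, Adv. Math. 419 (2023), 108963.
\bibitem{KVW2} M.-J. Kang, A. F. Vasseur, Y. Wang, Time-asymptotic stability of
generic Riemann solutions for compressible Navier--Stokes--Fourier equations,
arXiv:2306.05604.
\bibitem{LL} J. Li, Z. Liang, On local classical solutions to the Cauchy problem
of the two-dimensional barotropic compressible Navier--Stokes equations with
vacuum, J. Math. Pures Appl. 102 (2014), 640--671.
\bibitem{LW} L. Li, Y. Wang, Stability of the planar rarefaction wave to
two-dimensional compressible Navier--Stokes equations, SIAM J. Math. Anal. 50
(2018), 4937--4963.
\bibitem{LLY} Q. Li, Z. Liang, Z. Ye, Global large-data strong solutions to the
2D barotropic compressible Navier--Stokes equations with linear bulk viscosity,
arXiv:2611.29247.
\bibitem{Lions} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2,
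Oxford University Press, 1998.
\bibitem{MN85} A. Matsumura, K. Nishihara, On the stability of travelling wave
solutions of a one-dimensional model system for compressible viscous gas, Japan
J. Appl. Math. 2 (1985), 17--25.
\bibitem{MN86} A. Matsumura, K. Nishihara, Asymptotics toward the rarefaction
waves of the solutions of a one-dimensional model system for compressible
viscous gas, Japan J. Appl. Math. 3 (1986), 1--13.
\bibitem{MN92} A. Matsumura, K. Nishihara, Global stability of the rarefaction
wave of a one-dimensional model system for compressible viscous gas, Comm. Math.
Phys. 144 (1992), 325--335.
\bibitem{Sol} V. A. Solonnikov, Solvability of the initial-boundary-value
problem for the equations of motion of a viscous compressible fluid, J. Soviet
Math. 14 (1980), 1120--1133.
\bibitem{VK} V. A. Vaigant, A. V. Kazhikhov, On existence of global solutions to
the two-dimensional Navier--Stokes equations for a compressible viscous fluid,
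Siberian Math. J. 36 (1995), 1108--1141.
\bibitem{WW} T. Wang, Y. Wang, Nonlinear stability of planar viscous shock wave
to three-dimensional compressible Navier--Stokes equations, arXiv:2204.09428.
\bibitem{ZZ} L. Zhang, H. Zhao, Stability of viscous shock waves of the
compressible Navier--Stokes system with large initial perturbations,
arXiv:2611.29329.
\bibitem{Z} K. Zumbrun, Stability of large-amplitude shock waves of compressible
Navier--Stokes equations, in: Handbook of Mathematical Fluid Dynamics, Vol. III,
North-Holland, 2004, 311--533.
\end{thebibliography}

\end{document}
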